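\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vS}{\check{\mathcal S}}
\newcommand{\vV}{\check{\mathbf V}}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
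\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\EE}{\mathrm E}
\newcommand{\an}{\mathrm{an}}
\newcommand{\lalg}{\mathrm{lalg}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\smatr}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Irreducibility and restriction to open subgroups]{On $p$-adic representations of the quaternion algebra over $\Q_p$: irreducibility and restriction to open subgroups}
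\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be the quaternion division algebra over $\Q_p$, for any prime $p$. We show that the Banach space representation of $D^\times$ which Scholze's functor attaches to any absolutely irreducible two-dimensional Galois representation is irreducible modulo a finite dimensional subspace. The restriction of this quotient to every open subgroup is multiplicity free, and its decomposition is given by quadratic self-twists. The same holds for its locally analytic vectors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and put $G=\GL_2(\Q_p)$. Let $D$ be the quaternion division algebra with centre $\Q_p$, and $D^1$ its group of elements of reduced norm one. Coefficients are taken in a finite extension $E$ of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$.

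Using the Lubin--Tate tower, Scholze \cite{Sch} attached to an admissible smooth torsion representation $\pi$ of $G$ representations $\cS^i(\pi)$ of $D^\times\times G_{\Q_p}$. Passing to the limit gives functors $\vS^i$ on admissible unitary Banach space representations \cite{Pas}. Let $\rho:G_{\Q_p}\to\GL_2(E)$ be continuous and absolutely irreducible, and let $\Pi(\rho)$ correspond to it under the $p$-adic local Langlands correspondence \cite{Col,CDP}. Set
\[
\JL(\rho)=\Hom_{G_{\Q_p}}\big(\rho(-1),\vS^1(\Pi(\rho))\big),\qquad J(\rho)=\JL(\rho)/\JL(\rho)^{\lalg},
\]
where $\lalg$ denotes the vectors that are locally algebraic for $D^1$.

Hu and Wang \cite[Thm.~1.1]{HW} proved that $\JL(\rho)$ has finite length and that $J(\rho)$ is irreducible, provided $p\geq5$, the reduction of $\rho$ is generic, and $\rho$ is of global origin. Finite length is now well understood. Liu and Wang \cite{LW} removed the global hypothesis. Ding \cite{Ding} proved finite length for every admissible Banach representation of $D^\times$ with an infinitesimal character, and $\JL(\rho)$ has one for $p>2$ by \cite{DPS}. As for irreducibility, Xiao \cite{Xiao} proved it for the locally analytic vectors $J(\rho)^{\an}$, again for $p\geq5$ and generic reduction. Since $D^\times$ is compact modulo its centre, one may also ask whether $J(\rho)$ breaks into more and more pieces under smaller and smaller subgroups.

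\medskip
\textbf{Question}. Is $J(\rho)$ irreducible for all $p$ and all $\rho$? How does it decompose under an open subgroup of $D^\times$?
\medskip

For a representation $V$ of $D^\times$ with a central character, let $X(V)$ be the group of characters $\eta$ of $\Q_p^\times$ with $V\cong V\otimes\eta\circ\Nrd$. These characters are quadratic. Let $D_V^\times$ be the intersection of the kernels of the $\eta\circ\Nrd$ for $\eta\in X(V)$.

\begin{theorem}\label{thm:main}
Let $p$ be any prime and $\rho:G_{\Q_p}\to\GL_2(E)$ any continuous absolutely irreducible representation.
\begin{itemize}
\item[(i)] We have $\vS^1(\Pi(\rho))\cong\rho(-1)\otimes\JL(\rho)$, and $\JL(\rho)^{\lalg}$ is finite dimensional. Both $J(\rho)$ and $J(\rho)^{\an}$ are infinite dimensional and absolutely irreducible.
\item[(ii)] Let $V$ be $J(\rho)$ or $J(\rho)^{\an}$. After a finite extension of $E$,
\[
V|_{D_V^\times}=V_1\oplus\cdots\oplus V_{|X(V)|},
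\]
where the $V_i$ are absolutely irreducible and pairwise non-isomorphic under \emph{every} open subgroup of $D_V^\times$.
\end{itemize}
\end{theorem}

Thus the restriction of $V$ to any open subgroup is multiplicity free, of length at most $4$ if $p>2$ and at most $8$ if $p=2$. A closed subspace that is stable under some open subgroup is stable under all of $D^1$. The method also covers reducible Galois representations. Let $\vV$ denote Colmez's functor.

\begin{theorem}\label{thm:all}
Let $\Pi$ be an admissible unitary Banach representation of $G$ of finite length, with a central character. Then $\vS^1(\Pi)$ has finite length under $D^\times$. For $E$ large enough it has exactly $\dim_E\vV(\Pi)$ infinite dimensional constituents. For each such constituent $J$, Theorem \ref{thm:main}(ii) holds for $V=J$ and $V=J^{\an}$.
\end{theorem}

\begin{remark}
The group $X(V)$ contains every $\eta$ with $\rho\cong\rho\otimes\eta$. So the bound $4$ is attained when $\rho$ has projective image $(\Z/2)^2$. For such $\rho$, by contrast, $\Pi(\rho)|_{\SL_2(\Q_p)}$ is not multiplicity free \cite{BS}. At the other extreme, Proposition \ref{prop:twists} gives modular $\rho$ for which $V$ is irreducible under every open subgroup. We do not determine $X(V)$ in terms of $\rho$ in general.
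\end{remark}

As in \cite{HW}, we match a lower bound for the size of a representation of $D^\times$ against an upper bound for the size of $\JL(\rho)$, but we obtain both bounds differently. We measure size by the rank $\rk\Pi$ of the dual of $\Pi$ over the Iwasawa algebra of a subgroup $T\cong\Z_p$ of the unramified torus. It is defined on a category $\cC$ which contains the representations with an infinitesimal character (Definition \ref{def:C}). Put
\[
d=2(p+1)\ \text{ if }p>2,\qquad d=12\ \text{ if }p=2.
\]

\begin{theorem}\label{thm:criterion}
Every $\Pi\in\cC$ has finite length, and $d$ divides $\rk\Pi$. Suppose that $J\in\cC$ has rank $d$ and has no non-zero finite dimensional subrepresentation or quotient. Then $V=J$ and $V=J^{\an}$ are absolutely irreducible and satisfy Theorem \ref{thm:main}(ii).
\end{theorem}

The proof uses the symbols of the Casimir element at radii close to one, a method due to Sorgdrager \cite{Sor} and developed in \cite{Ding}. We apply it to subgroups that shrink towards $T$, with weights for which the characteristic variety lies in the curve
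\[
yz=0,\qquad x^{2q}=y^{p+1}+z^{p+1},
\]
where $q$ is a power of $p$. The normalizer of the torus permutes the branches of this curve transitively, and their degrees over the $x$-axis do not depend on $q$. This gives a lower bound which does not deteriorate as the subgroup shrinks.

For the upper bound we tensor, over the Hecke algebra, the completed homology of a Shimura curve with that of a definite quaternion algebra. The Casimir elements of $D^\times$ and $G$ agree on this module. Computing its Hilbert series in two ways expresses $\rk\vS^1(\Pi(\rho))$ through the dimension of $\rho$. No deformation ring has to be computed, which is why genericity plays no role.

Section \ref{sec:casimir} computes the symbols, and Section \ref{sec:criterion} proves Theorem \ref{thm:criterion}. Section \ref{sec:scholze} gives the upper bound and excludes finite dimensional quotients. Section \ref{sec:main} determines the Galois action and completes the proofs. The appendix treats the filtrations that we use.

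\subsection{Notation}
Let $K=\Q_{p^2}$, with conjugation $a\mapsto\bar a$. We assume $K\subset E$, enlarge $E$ when needed, and normalize $v(p)=1$. Put $\kappa=1$ if $p>2$ and $\kappa=2$ if $p=2$, so that $d=2(p+1)p^{\kappa-1}$. The cyclotomic character is $\varepsilon$ and its reduction is $\omega$. Our normalizations are those of \cite{HW}; in particular $\Pi(\rho)$ has central character $\varepsilon^{-1}\det\rho$.

A \emph{Banach representation} is admissible and unitary, with central character $\zeta$, and irreducibility is topological. Scholze's functors preserve central characters and commute with twists by characters of $\Q_p^\times$ (cf.~\cite[\S7]{DPS}). After a twist we may therefore assume, as we do throughout, that $\zeta$ is trivial on $p^{\Z}(1+p^\kappa\Z_p)$.

For a compact group $H$ we write $\Lambda(H)=\cO\br{H}$, $\cD(H)$ for the distribution algebra, and $\rk_H$ for the rank over $\Lambda(H)$. A \emph{lattice} in the dual $\Pi^*$ is the Schikhof dual $M$ of an invariant open bounded lattice in $\Pi$, and $\overline M=M/\varpi M$. By \cite[Thm.~7.1]{ST}, the functor $\Pi\mapsto\Pi^{\an}$ is exact, $\Pi^{\an}$ is dense in $\Pi$, and its dual is $\cD(H)\otimes_{\Lambda(H)}M$.

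\section{Casimir elements and mod $p$ representations}\label{sec:casimir}

We use the valuations $w$ and $v_s$ and the completions $\cD_s$ and $M_s$ of the appendix.

\subsection{Two families of uniform groups}
Write $D=K\oplus Kj$ with $j^2=p$ and $ja=\bar aj$. Choose $\vartheta$ with $\cO_K=\Z_p[\vartheta]$, and let $\delta$ be the unit $\vartheta-\bar\vartheta$. We split $D$ over $E$ by $a\mapsto\smatr a00{\bar a}$ and $j\mapsto\smatr01p0$, and also write $j$ for this element of $G$. Let $\mathfrak I$ be the upper triangular Iwahori order. Denote by $U_D^k$ and $U_G^k$ the images of $1+j^k\cO_D$ and $1+j^k\mathfrak I$ modulo the centre. For $k\geq2\kappa$ they act on our representations.

Let $n\geq2$ and $q=p^{n+1-\kappa}$. Consider the elements
\[
\begin{array}{llll}
\gamma_1=\exp(p^\kappa\vartheta),&\gamma_2=\exp(p^nj),&\gamma_3=\exp(p^n\vartheta j)&\text{of }D^\times/\Q_p^\times,\\[3pt]
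\gamma_1'=\smatr{\exp(p^{n+1})}001,&\gamma_2'=\smatr1{p^n}01,&\gamma_3'=\smatr10{p^{n+1}}1&\text{of }G/\Q_p^\times,
\end{array}
\]
and put
\[
T=\gamma_1^{\Z_p},\quad H_n=TU_D^{2n+1},\qquad T'=(\gamma_2'\gamma_3')^{\Z_p},\quad H_n'=U_G^{2n+1}.
\]
The groups $H_n$ and $H_n'$ are uniform, with ordered bases $(\gamma_i)$ and $(\gamma_i')$, and $[H_n:U_D^{2n+1}]=q$. We give these bases the weights
\[
(p+1,\,2q,\,2q)\qquad\text{and}\qquad(q(p+1),\,2q,\,2q).
\]
An element $u$ of $U_D^{2n+1+2k}$ is an ordered product of powers of $\gamma_1^{qp^k},\gamma_2^{p^k},\gamma_3^{p^k}$, so $w(u-1)\geq2qp^k$. The same bound holds on $U_G^{2n+1+2k}$. Commutators of basis elements lie in $U_D^{2n+1+2\kappa}$ and in $U_G^{4n+1}$ respectively. Hence condition \eqref{eq:comm} holds for $H_n$, $H_n'$ and their product.

Write $x_i,x_i'$ for the symbols of $\gamma_i-1,\gamma_i'-1$, and set
\[
(x,y,z)=(x_1,\ x_3-\bar\vartheta x_2,\ x_3-\vartheta x_2),\qquad(x',y',z')=(x_1',x_2',x_3').
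\]
The graded rings of $\F\br T$ and $\F\br{T'}$ are $\F[x]$ and $\F[y'+z']$.

\subsection{The symbol of the Casimir element}
Let $e,f,h$ be the standard basis of $\mathfrak{pgl}_2(E)$ and $C=h^2/4+h/2+fe$. We write $C'$ for the same element viewed in $\cD(H_n')$. Put
\begin{align*}
\phi_1&=-\delta^{-2}yz,&\phi_2&=\delta^{-2}(x^{2q}-y^{p+1}-z^{p+1}),\\
\phi_1'&=y'z',&\phi_2'&=x'^2+y'^pz'+y'z'^p,
\end{align*}
and let $\mathsf p$ be the symbol of $p$.

\begin{proposition}\label{prop:symbol}
Let $m$ be large and even, and $s=1/(2qp^m(p-1))$. The element $p^{2m+2n+3}C$ of $\cD_s(H_n)$ has valuation $2p/(p-1)$ and symbol
\[
\mathsf p^2\phi_1^{p^m}+\mathsf p\,\phi_2^{p^m}+\phi_1^{p^{m+1}}.
\]
The same holds for $C'$, with $\phi_i'$ in place of $\phi_i$.
\end{proposition}

\begin{proof}
Suppose $v_s(b)=\sigma$. In the series $\log(1+b)$, the only term of least valuation is that of degree $p^a$ if $1<(p-1)p^a\sigma<p$. If $(p-1)p^a\sigma=1$, there are two such terms, of degrees $p^a$ and $p^{a+1}$. For our $s$ we have $(p-1)qp^mv_s(\gamma_1-1)=(p+1)/2$, and $(p-1)p^mv_s(\gamma_i-1)=1$ for $i=2,3$. Put $\xi_i=\log\gamma_i$. Then $qp^m\xi_1$ has symbol $x^{qp^m}$, and $p^{m+1}\xi_i$ has symbol $\mathsf px_i^{p^m}+x_i^{p^{m+1}}$ for $i=2,3$. Now
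\[
\xi_1=p^\kappa\delta h/2,\qquad\xi_3-\bar\vartheta\xi_2=p^n\delta e,\qquad\xi_3-\vartheta\xi_2=-p^{n+1}\delta f.
\]
Since $m$ is even, the elements $p^{m+n+1}h/2$, $p^{m+n+1}e$, $p^{m+n+2}f$ have symbols
\[
\delta^{-1}x^{qp^m},\qquad\delta^{-1}(\mathsf py^{p^m}+z^{p^{m+1}}),\qquad-\delta^{-1}(\mathsf pz^{p^m}+y^{p^{m+1}}).
\]
In $\cD_s(H_n')$ the same computation gives the symbols
\[
x'^{p^m},\qquad\mathsf py'^{p^m}+y'^{p^{m+1}},\qquad\mathsf pz'^{p^m}+z'^{p^{m+1}}.
\]
After multiplication by $p^{2m+2n+3}$, both $h^2/4$ and $fe$ have valuation $2p/(p-1)$, while the valuation of $h/2$ tends to infinity with $m$. Adding the two symbols gives the formula, as $\delta^2\in\Z_p^\times$.
\end{proof}

\begin{corollary}\label{cor:support}
Let $M$ be a finitely generated $\cO$-flat $\Lambda(H_n)$-module. If $C$ acts by a scalar on $\cD(H_n)\otimes M$, then $\gr\overline M$ is supported on $\phi_1=\phi_2=0$. The analogous statement holds for $H_n'$.
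\end{corollary}

\begin{proof}
For large $m$, subtracting a fixed scalar from $C$ does not change its symbol. This symbol therefore kills $\gr M_s$. By Lemma \ref{lem:compare}, the coefficient of each power of $\mathsf p$ kills $\gr\overline M$.
\end{proof}

\begin{corollary}\label{cor:two}
Let $N$ be a finitely generated $\cO$-flat $\Lambda(H_n\times H_n')$-module such that $C=C'$ on $N_s$ for all small $s$. Then $N$ is finite over $\Lambda(T\times H_n')$ and over $\Lambda(H_n\times T')$, and
\[
\rk_{T\times H_n'}N=\frac{p+1}2\,\rk_{H_n\times T'}N.
\]
\end{corollary}

\begin{proof}
As above, $\gr\overline N$ is supported on $\phi_1=\phi_1'$, $\phi_2=\phi_2'$. This locus meets each of the subspaces $x=x'=y'=z'=0$ and $x=y=z=y'+z'=0$ only at the origin. So $\gr\overline N$ is finite over $\F[x,x',y',z']$ and over $\F[x,y,z,y'+z']$. For either ring, the coefficient of $(1-t)^{-4}$ in the Hilbert series is the rank divided by the product of the degrees of the variables. The two products are $4q^3(p+1)^2$ and $8q^3(p+1)$.
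\end{proof}

\subsection{The characteristic curve}
Let $\cY_n$ be the curve $\phi_1=\phi_2=0$, and call its irreducible components \emph{branches}. For $p>2$ there are four of them:
\[
\{z=0,\ x^q=\pm y^{(p+1)/2}\},\qquad\{y=0,\ x^q=\pm z^{(p+1)/2}\}.
\]
Each has degree $(p+1)/2$ over the $x$-axis. For $p=2$ there are two, $\{z=0,\ x^{2q}=y^3\}$ and $\{y=0,\ x^{2q}=z^3\}$, each of degree $3$. Let $\widetilde K=K^\times\cup K^\times j$, and let $\mu_{p+1}\subset K^\times\cap D^1$ be the group of $(p+1)$-th roots of unity.

\begin{lemma}\label{lem:branches}
The group $\widetilde K$ normalizes $H_n$, preserves $v_s$ for small $s$, and permutes the branches transitively. The subgroup $\mu_{p+1}$ preserves each branch.
\end{lemma}

\begin{proof}
For $a\in\cO_K^\times$, the symbol of $\exp(p^naj)-1$ is $\delta^{-1}(ay-\bar az)$. Hence conjugation preserves the valuations of the $\gamma_i-1$. An element $u\in K^\times$ sends $(x,y,z)$ to $(x,(u/\bar u)y,(\bar u/u)z)$, and $j$ sends it to $(-x,-z,-y)$. Modulo $p$, the quotient $u/\bar u$ runs through $\mu_{p+1}$, and it equals $u^2$ if $u\in\mu_{p+1}$.
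\end{proof}

For a finite $\cD_s(H_n)$-module $Y$ with $\gr Y$ supported on $\cY_n$, let $m_\fb(Y)$ be the multiplicity of $\gr Y$ along the branch $\fb$. When $p=2$, the next lemma makes up for the two missing branches.

\begin{lemma}\label{lem:even}
Let $p=2$. Let $\iota$ be one of the two automorphisms of $\Lambda(H_n)$ with $\iota(\gamma_1)=\pm\gamma_1$ and $\iota(\gamma_i)=\gamma_i^{-1}$ for $i=2,3$. If $s$ is small and $Y$ admits an $\iota$-semilinear involution, then every $m_\fb(Y)$ is even.
\end{lemma}

\begin{proof}
Here $\iota$ is conjugation by $\delta$, possibly twisted by the quadratic character of $H_n/U_D^{2n+1}$. It preserves $v_s$ for small $s$. Its ring of invariants $\cD_s^\iota$ contains
\[
\gamma_1^2-1,\qquad\gamma_i+\gamma_i^{-1}-2\quad(i=2,3),\qquad(\gamma_1-1)\gamma_2+\iota\big((\gamma_1-1)\gamma_2\big).
\]
For small $s$ their symbols can be computed modulo $2$. They are $x^2$, $x_i^2$ and $xx_2^2$. Let $A_0$ be the $\gr E$-algebra that these generate. Then $\gr\cD_s$ and $\gr\cD_s^\iota$ are finite over $A_0$. So finite $\cD_s^\iota$-modules have well-defined, additive multiplicities on $\Spec A_0$.

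Write $Y=Y^+\oplus Y^-$ for the eigenspaces of the involution, with the induced filtrations. The element $\gamma_2-\gamma_2^{-1}$ maps $Y^\pm$ to $Y^\mp$ and has symbol $x_2^2$. Hence $\gr Y^+$ and $\gr Y^-$ become equal inside $\gr Y$ after inverting $x_2^2$. Since $x_2=\delta^{-1}(y-z)$ vanishes on neither branch, the multiplicities of $Y$ on $\Spec A_0$ are even.

It remains to compare these with the $m_\fb(Y)$. The two branches have distinct images in $\Spec A_0$, because $y^2,z^2\in A_0$. Each maps birationally onto its image: $x$ lies in the function field of the image, and $y=x^{2q}/y^2$, or $z=x^{2q}/z^2$, on the branch.
\end{proof}

\section{An irreducibility criterion}\label{sec:criterion}

\begin{definition}\label{def:C}
Let $\cC$ be the category of Banach representations $\Pi$ of $D^\times$ such that, for a lattice $M\subset\Pi^*$ and every $n\geq2$, the graded module of $\overline M$ for $H_n$ is supported on $\cY_n$. Such an $M$ is finite over $\Lambda(T)$, and we put $\rk\Pi=\rk_TM$.
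\end{definition}

The condition is independent of $M$ by Lemma \ref{lem:compare}. The category $\cC$ is stable under subquotients and extensions. The rank is additive, and vanishes exactly on finite dimensional representations.

\subsection{Locally algebraic vectors}
Finite dimensional continuous representations of open subgroups of $D^1$ are semisimple and locally algebraic (cf.~\cite[Prop.~6.13]{Pas}). So $\Pi^{\lalg}$ is the union of the finite dimensional subrepresentations of $\Pi$. The use of coadjoint orbits and Galois conjugation in the next proof also appears in \cite[\S5]{Ding}.

\begin{proposition}\label{prop:lalg}
If $\Pi\in\cC$, then $\Pi^{\lalg}$ is finite dimensional and $\Pi$ has finite length.
\end{proposition}

\begin{proof}
Let $U$ be a small uniform open subgroup of $D^1$, identified with its image modulo the centre, and let $L$ be its Lie lattice. If $\nu$ elements generate $M$ over $\Lambda(T\cap U)$, then every eigenspace of $T\cap U$ in $\Pi\otimes\overline E$ has dimension at most $\nu$. Write $\Pi^{\lalg}|_U$ as a direct sum of representations $\Sym^k\otimes\tau$, with $\tau$ smooth and irreducible over $E$. The summands with a given $\tau$ and a given parity of $k$ share an eigencharacter of $T\cap U$, so there are at most $\nu$ of them. It suffices to show that only finitely many $\tau$ occur.

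Let $c$ be minimal such that $U^{p^c}$ acts trivially on $\tau$, and suppose $c\geq2$. The eigenspaces of $T\cap U$ in $\tau\otimes\overline E$ also have dimension at most $\nu$, so $\dim\tau\leq\nu p^c$. Put $c'=\lfloor c/2\rfloor$. The characters of $U^{p^{c-c'}}/U^{p^c}\cong L/p^{c'}L$ in $\tau\otimes\overline E$ form a subset of $L^*/p^{c'}L^*$ which contains a primitive vector. As $\tau$ is defined over $E$, this subset is stable under $U\times\varepsilon(G_E)$, where the open subgroup $\varepsilon(G_E)\subset\Z_p^\times$ acts by scalars.

The trace form on $L[1/p]$ is anisotropic. Hence the tangent space $\lambda^\perp+\Q_p\lambda$ to the orbit of a non-zero vector $\lambda$ is the whole space, and the orbit is open. The compact set $L^*\smallsetminus pL^*$ thus consists of finitely many compact open orbits. They are all invariant under translation by $p^{c_0}L^*$, for some $c_0$ independent of $\tau$. We obtain $p^{3(c'-c_0)}\leq\dim\tau\leq\nu p^c$, which bounds $c$.

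If $\Pi/\Pi^{\lalg}$ is non-zero, it has an irreducible closed subrepresentation, because its dual is noetherian. This subrepresentation has positive rank. Finite length follows by induction on the rank.
\end{proof}

\subsection{A lower bound for the rank}

\begin{lemma}\label{lem:free}
Let $\Pi\in\cC$ have no non-zero finite dimensional quotient. Then $\Pi^*$ is free over $\Lambda(T)[1/p]$. For every $n$ and all small $s$ we have $M_s=\cD_s(T)\otimes_{\Lambda(T)}M$, and the dual of $\Pi^{\an}$ is $\cM=\cD(T)\otimes_{\Lambda(T)}M$.
\end{lemma}

\begin{proof}
A torsion element $u\in M$ is killed by a distinguished polynomial in $\gamma_1-1$. The reduction of $\Lambda(H_n)u$ therefore has graded support in $\cY_n\cap\{x=0\}$, which is the origin. So $u$ generates a finite dimensional subrepresentation of $\Pi^*$, and $u=0$. Freeness follows, as $\Lambda(T)[1/p]$ is a principal ideal domain.

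By Lemma \ref{lem:compare}, $M_s$ is finite over $\cD_s(T)$, of rank $\rk\Pi$. The map $\cD_s(T)\otimes M\to M_s$ has dense and closed image, and its source is free of the same rank. Hence it is bijective. The last claim follows by letting $s\to0$.
\end{proof}

In this situation, a closed $H_n$-stable subspace $\cM'\subset\cM$ corresponds to a coherent subsheaf of a vector bundle on the open unit disc \cite[\S3]{ST}. It has a rank, which is positive if $\cM'\neq0$. Its closure in $M_s$ is the $\cD_s(H_n)$-module $\cM'_s=\cD_s(T)\otimes_{\cD(T)}\cM'$. Comparing ranks with those of graded modules gives
\begin{equation}\label{eq:rank}
\rk\cM'=\sum_\fb m_\fb(\cM'_s)\deg\fb,
\end{equation}
where $\deg\fb$ is the degree over the $x$-axis.

Put $T_p=1+p\cO_K$. Its image modulo the centre is $T$ if $p>2$, and $T\times\langle\delta\rangle$ if $p=2$. In the latter case $\delta^2\in1+4\Z_2$, so $\delta$ acts as an involution.

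\begin{proposition}\label{prop:lower}
If $\cM'$ is stable under $T_p$, then $\kappa$ divides each $m_\fb(\cM'_s)$. If it is stable under $\widetilde K$, then $\rk\cM'=ad$ for an integer $a$, and $m_\fb(\cM'_s)=a\kappa$ for all $\fb$.
\end{proposition}

\begin{proof}
The first claim is Lemma \ref{lem:even}, applied to the action of $\delta$. In the second, all multiplicities are equal by Lemma \ref{lem:branches}. Now use \eqref{eq:rank} and $\sum_\fb\deg\fb=d/\kappa$.
\end{proof}

\subsection{Restriction to open subgroups}

\begin{lemma}\label{lem:normal}
An open normal subgroup of $D^\times$ which contains $\mu_{p+1}$ contains $D^1$.
\end{lemma}

\begin{proof}
Filter $D^1$ by its intersections with the groups $1+j^k\cO_D$. The top quotient is $\mu_{p+1}$. The graded piece of odd degree $2k-1$ is $\F_{p^2}$, on which $u\in\mu_{p+1}$ acts by $u^2$. So commutators with $\mu_{p+1}$ fill this piece. The piece of degree $2k$ is the kernel of the trace on $\F_{p^2}$. The commutator pairing of the pieces of degrees $1$ and $2k-1$ is $(a,b)\mapsto a\bar b-\bar ab$, which maps onto it. Our subgroup thus surjects onto every graded piece, and it is open.
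\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Finite length is Proposition \ref{prop:lalg}. Divisibility follows from Proposition \ref{prop:lower}, applied to each infinite dimensional constituent.

Now let $J$ be as in the theorem, and let $\cM$ be the dual of $J^{\an}$. Fix $n\geq2$, and put $Q=\Q_p^\times(1+j^{2n+1}\cO_D)$ and $Q_1=T_pQ$. Both are normal of finite index in $\widetilde KQ$, and $Q_1/Q$ is an abelian $p$-group. Submodules are understood to be closed.

\emph{Step 1: irreducibility under $\widetilde KQ$.} A non-zero $\widetilde KQ$-stable submodule $\cM'$ has full rank by Proposition \ref{prop:lower}. Then $M_s/\cM'_s$ is a finite dimensional $H_n$-equivariant quotient of $J^*$, and it vanishes because $J^{\lalg}=0$. As this holds for all small $s$, we get $\cM'=\cM$. Hence $J^{\an}$, and therefore $J$, is irreducible under $\widetilde KQ$. The argument applies over every finite extension of $E$.

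\emph{Step 2: semisimplicity under $Q$ and $Q_1$.} We measure $Q$-submodules by their rank over $\cD(T^q)$, which is invariant under $\widetilde K$. A submodule of full rank equals $\cM$, by Step 1 applied to the intersection of its finitely many $\widetilde K$-translates. Take $\cM'\neq0$ of minimal rank, and a maximal family of its translates whose sum is direct. Every translate meets this sum in a submodule of rank $\rk\cM'$, and all the translates together span $\cM$. So the direct sum has full rank and equals $\cM$. Replacing one summand by a non-zero submodule preserves the rank, so the summands are simple. The same proof works for $Q_1$, and for $J^*$ in place of $\cM$.

\emph{Step 3: $D^1$ acts trivially on $A=\End_Q(\cM)$.} Decompose $\cM=\bigoplus\cM_i$ into simple $Q_1$-modules. By Proposition \ref{prop:lower}, each branch occurs in exactly one $\cM_{i,s}$, with multiplicity $\kappa$. In particular the $\cM_i$ are pairwise non-isomorphic and there are at most four of them. Enlarge $E$ so that they are absolutely simple and all characters of $Q_1/Q$ are defined over $E$. An endomorphism of $\cM_i$ has an eigenvalue on the non-zero finite dimensional space $\cM_i/(\gamma_1-1)\cM_i$, after an extension of scalars. Hence $\End_{Q_1}(\cM_i)=E$.

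Let $A=\bigoplus_\theta A_\theta$ be the decomposition under conjugation by $Q_1/Q$. An element of $A_\theta$ is semilinear for the automorphism $g\mapsto\theta(g)^{-1}g$ of $\cD(H_n)$. Since $\theta\equiv1\bmod\varpi$, this automorphism induces the identity on $\gr\cD_s$ for small $s$. A semilinear isomorphism $\cM_i\to\cM_k$ extends to the completions and so preserves the multiplicities, which forces $i=k$. Therefore $A=\prod_iA_i$ with $A_i=\End_Q(\cM_i)$. Each non-zero $A_{i,\theta}$ is a line, spanned by a unit $a$ such that $a^{p^k}$ is a scalar for some $k$.

By Lemma \ref{lem:branches}, $\mu_{p+1}$ preserves each $\cM_i$. It commutes with $T_p$, so it preserves each line $A_{i,\theta}$. It acts there by a character whose order divides both $p+1$ and $p^k$, hence trivially. By Lemma \ref{lem:normal}, $D^1$ acts trivially on $A$. Thus $D^\times$ acts on $A$ through $\Q_p^\times/\Nrd(Q)=\Q_p^\times/\Q_p^{\times2}$, and
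\begin{equation}\label{eq:A}
A=\bigoplus_{\eta\in X(J^{\an})}\Hom_{D^\times}(\cM,\cM\otimes\eta\circ\Nrd).
\end{equation}
Each summand is a line. In particular $A$ does not depend on $n$.

\emph{Step 4: $A$ is commutative.} If $p>2$, then $Q_1/Q$ is cyclic, so each $A_i$ is generated by one element. Let $p=2$, and suppose that some $A_i$ is not commutative. Only quadratic $\theta$ occur, by \eqref{eq:A}. After enlarging $E$, we find anticommuting involutions $a,a'\in A_i$ such that $a$ commutes with $\gamma_1$ and anticommutes with $\delta$, while $a'$ does the opposite. Put $\cM'=\ker(a-1)\subset\cM_i$. This is an $H_n$-submodule with $\cM_i=\cM'\oplus\delta\cM'$, so its non-zero multiplicities equal $1$. But $\delta a'$ is an involution of $\cM'$, semilinear for $\gamma_1\mapsto-\gamma_1$, $\gamma_2\mapsto\gamma_2^{-1}$, $\gamma_3\mapsto\gamma_3^{-1}$. This contradicts Lemma \ref{lem:even}.

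The algebra $\End_Q(J^*)$ is a $D^\times$-stable subalgebra of $A$, so it is also commutative and has a description like \eqref{eq:A}. For both choices of $V$, after one finite extension of $E$ we get
\[
\End_Q(V)=\End_{D_V^\times}(V)\cong E^{|X(V)|}\quad\text{for all }n.
\]
By Step 2, the primitive idempotents cut out absolutely irreducible, pairwise non-isomorphic representations of $Q$. This proves the theorem, since the product of any open subgroup with the centre contains $Q$ for large $n$.
\end{proof}

\section{Scholze's functor and a rank computation}\label{sec:scholze}

\subsection{Blocks and Scholze's functor}
Let $\bar\rho$ be a semisimple two-dimensional representation of $G_{\Q_p}$ over $\F$, with determinant $\zeta\varepsilon\bmod\varpi$. Let $\fC$ be the Pontryagin dual of the corresponding block of locally admissible representations of $G$ with central character $\zeta$. If $\bar\rho$ is absolutely irreducible, the block has one irreducible object, which is supersingular. If $\bar\rho=\chi_1\oplus\chi_2$, its irreducible objects are the constituents of the principal series
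\[
\pi_1=\Ind(\chi_1\otimes\chi_2\omega^{-1}),\qquad\pi_2=\Ind(\chi_2\otimes\chi_1\omega^{-1}).
\]
Let $R$ be the maximal $\cO$-flat quotient of the pseudo-deformation ring of $\bar\rho$ with determinant $\zeta\varepsilon$. Then $\Spec R$ is irreducible of dimension $4$ \cite[\S5]{BIP}. A \emph{point} of a finite $R$-algebra is a prime $\fx$ that becomes a maximal ideal after inverting $p$. We call it \emph{irreducible} if the associated representation $\rho_\fx$ is absolutely irreducible. We extend scalars to the residue field of a point without comment.

\begin{theorem}[\cite{CDP,PT}]\label{thm:PT}
The following hold for every $p$.
\begin{itemize}
\item[(i)] The category $\fC$ is equivalent to that of pseudo-compact modules over a finite $R$-algebra.
\item[(ii)] The functor $\vV$ is exact and kills exactly the objects with trivial $\SL_2(\Q_p)$-action. It identifies the resulting quotient category with the category of pseudo-compact modules over a quotient of $\cO\br{G_{\Q_p}}$.
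\item[(iii)] An absolutely irreducible Banach representation has reduction of finite length. It is either a subquotient of a unitary principal series or some $\Pi(\rho)$, and $\vV(\Pi(\rho))=\rho$.
\item[(iv)] A Banach representation in the block that is killed by a power of an irreducible point $\fx$ is a finite successive extension of copies of $\Pi(\rho_\fx)$. There are no non-split extensions between $\Pi(\rho_\fx)$ and a character.
\end{itemize}
\end{theorem}

By (ii), the infinite dimensional constituents of the reduction of $\Pi(\rho)$, counted with multiplicity, depend only on the block. Every infinite dimensional irreducible object of the block is among them.

For $M\in\fC$ put $\vS^i(M)=\cS^i(M^\vee)^\vee$; this is a homological $\delta$-functor. If $M$ is a lattice in $\Pi^*$, then $\vS^i(\Pi)^*=\vS^i(M)[1/p]$. Write $R\cS$ for the derived form of Scholze's functor. Write $\DD$ for derived smooth duality modulo $p$, whose cohomology groups are the higher duals of \cite{Koh}.

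\begin{theorem}\label{thm:S}
Let $\pi$ be an admissible smooth representation of $G$.
\begin{itemize}
\item[(i)] \cite{Sch} Each $\cS^i(\pi)$ is admissible, and it vanishes for $i>2$. Moreover $\cS^0(\pi)=\pi^{\SL_2(\Q_p)}$, with trivial action of $D^1$. If $\pi$ is a character, all $\cS^i(\pi)$ are finite.
\item[(ii)] \cite{Lud,JoL} If $\pi$ is a principal series over $\F$, then $\cS^2(\pi)=0$.
\item[(iii)] \cite{HM} If $\varpi\pi=0$, then $R\cS(\DD\pi)[2]\cong\DD R\cS(\pi)$ as complexes of representations of $D^\times$.
\end{itemize}
\end{theorem}

\subsection{Completed homology}\label{ss:global}
Let $F$ be a real quadratic field in which $p=\fp\fq$ splits. Let $B_0$ be the quaternion algebra over $F$ ramified exactly at the infinite places, and $B$ the one ramified exactly at $\fp$ and one infinite place. Fix an absolutely irreducible $\bar r:G_F\to\GL_2(\F)$, modular of parallel weight two, such that $\bar r(1)|_{G_{F_\fp}}$ has semisimplification $\bar\rho$. Fix also a totally even Hecke character $\psi$ of finite order, lifting the central character attached to $\bar r$, with $\psi_\fp=\zeta$.

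Such data exist for every block. Take a CM quadratic extension of $F$ in which $\fp$ is split if $\bar\rho$ is reducible, and inert otherwise. Finite order characters at finitely many places extend to a finite order Hecke character \cite[Lem.~4.1.1]{CHT}. So we may take $\bar r$ to be induced from a character that is prescribed above $\fp$ and differs from its conjugate. It comes from a CM form of parallel weight two. By the same lemma, we can multiply the central character of this form by a character of $p$-power order to obtain $\psi$.

Let $\cU$ be a level away from $\fp$, small enough that the towers for $B_0$ and $B$, taken modulo the centre, have no non-trivial stabilizers. Let $\fm$ be the ideal of the Hecke algebra attached to $\bar r$. In the notation of \cite[\S5]{HW}, let $P=P(\cU)$ and $P_D$ be the Schikhof duals of
\[
S_\psi(\cU,\cO)_\fm\qquad\text{and}\qquad\widehat H^1_\psi(\cU,\cO)_\fm,
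\]
the $p$-adic automorphic forms on $B_0^\times$ and the completed cohomology of the Shimura curves for $B$. Let $\T=\T(\cU)$ be the completed Hecke algebra acting faithfully on $P\neq0$, and $r_\fm:G_F\to\GL_2(\T)$ its Galois representation. We use the following facts.

\begin{itemize}
\item[(G1)] We have $\vS^1(P)=P_D$ and $\vS^0(P)=\vS^2(P)=0$. The modules $P$ and $P_D$ are finitely generated and projective over compact open subgroups, in the category with fixed central character. This follows from \cite[Thm.~6.2]{Sch} on taking $\psi$-parts (cf.~\cite[Prop.~6.3]{Pas}), because the stabilizers are trivial and localization at $\fm$ kills $H^0$ and $H^2$ of the curves.
\item[(G2)] The Galois module $\widehat H^1_\psi(\cU,\cO)_\fm$ is $r_\fm$-typic \cite[\S5]{Sch}. The locally algebraic vectors of both spaces come from classical automorphic representations, and $\T$ acts semisimply on them. These representations satisfy local-global compatibility at $\fp$ \cite{Sai,Ski}.
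\item[(G3)] We have $P\in\fC$, and $R$ acts on $P$ through the map $R\to\T$ given by $r_\fm(1)|_{G_{F_\fp}}$ \cite[\S7]{PT}.
\end{itemize}

Since $P$ has finite cosocle, it corresponds under Theorem \ref{thm:PT}(i) to a finite $R$-module, on which $\T$ acts faithfully. Hence $\T$ is finite over $R$, the object $P/\fm P$ has finite length, and $(P/\fy P)[1/p]\neq0$ for every point $\fy$ of $\T$. Applying $\vS^i$ to a presentation $P^k\to P\to P/\fy P\to0$, and using Theorem \ref{thm:S}(i), we see that
\begin{equation}\label{eq:fibre}
P_D/\fy P_D\longrightarrow\vS^1(P/\fy P)
\end{equation}
has kernel and cokernel finitely generated over $\cO$.

\begin{lemma}\label{lem:types}
For $n\geq2$ we have $\rk_{H_n}P_D=(2/q)\rk_{H_n'}P$. The ring $\T$ is reduced, and its irreducible points are dense in $\Spec\T$.
\end{lemma}

\begin{proof}
Let $\psi_0$ be a character of $\Q_p$ with kernel $p\Z_p$. The formula $1+a\mapsto\psi_0(\tr(j^{-4n-1}a))$ defines a character of $U_G^{2n+1}$ and, with the reduced trace, one of $U_D^{2n+1}$. They come from ramified simple strata. The irreducible smooth representations of $G$ containing the first are supercuspidal, and they correspond under Jacquet--Langlands to those of $D^\times$ containing the second. In both cases the character occurs once \cite[\S\S15, 54, 56]{BH}.

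By freeness, the two eigenspaces have dimensions $\rk_{H_n'}P$ and $q\rk_{H_n}P_D$. Each automorphic representation contributes twice to $H^1$, which gives the formula.

For the rest we argue as in \cite[\S7]{Sch}. These eigenspaces reduce to the $U_G^{2n+1}$-invariants of $S_\psi(\cU,\F)_\fm$, up to extension of scalars. So an endomorphism of $S_\psi(\cU,\cO)_\fm$ that kills them for all $n$ is divisible by $\varpi$. Iterating, it is zero. Thus $\T$ embeds in the product of the residue fields at the supercuspidal points, and these points are irreducible by (G2).
\end{proof}

Let $N$ be the maximal $\cO$-flat quotient of $P_D\widehat\otimes_\T P$. It is finite over $\Lambda(H_n\times H_n')$. The next lemma follows the method of \cite{DPS2}.

\begin{lemma}\label{lem:sen}
We have $C=C'$ on $N_s$ for all small $s$. For a point $\fy$ of $\T$, the Casimir element acts by a scalar on $\cD(H_n)\otimes P_D/\fy P_D$ and on $\cD(H_n')\otimes P/\fy P$.
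\end{lemma}

\begin{proof}
Sen's theory in families \cite{Sen} gives a function $c$ on the rigid generic fibre of $\T$ with value $((a-b)^2-1)/4$ at a point with Sen weights $a,b$ at $\fp$. On the Banach spaces $P_s$ and $P_{D,s}$, the ring $\T$ acts by operators of norm at most $1$, and a high power of $\fm$ acts by operators of norm at most $|p|$. So $c$ acts on both, compatibly in $s$, as the limit of one sequence in $\T[1/p]$.

By (G2), $C'-c$ vanishes on every algebraic quotient of the finite free module $\cD(H_n')\otimes P$. These quotients separate points, because polynomial functions are dense in the locally analytic functions on $H_n'$. Hence $C'=c$ on $P_s$, and likewise $C=c$ on $P_{D,s}$. This gives the second claim. For the first, $N_s$ is a Hausdorff quotient of $P_{D,s}\widehat\otimes P_s$ on which the two actions of $\T$ agree.
\end{proof}

\begin{proposition}\label{prop:flat}
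The modules $P$ and $P_D$ are finite over $\T\br{T'}$ and $\T\br T$ respectively. There is a finite map $R_0=\cO\br{u_1,u_2}\to\T$ for which both are flat over $R_0$. In particular $\T$ is torsion-free over $R_0$, and equidimensional of dimension $3$.
\end{proposition}

\begin{proof}
For an irreducible point $\fy$, Lemma \ref{lem:sen} and Corollary \ref{cor:support} apply to $\Pi(\rho_\fy)$. Hence the graded module of every irreducible object of $\fC$ is supported on $\phi_1'=\phi_2'=0$, and so is finite over $\F[y'+z']$. By Nakayama's lemma, $P$ has finitely many generators $e_1,\dots,e_k$ over $\T\br{T'}$.

By Corollary \ref{cor:two}, finitely many pure tensors generate $N$ over $\Lambda(T\times H_n')$. So $N$ is a quotient of a finite sum of copies of $P\br T$, and is finite over $\T\br{T\times T'}$. Consider the $\T\br{T\times T'}$-linear map
\[
P_D\br{T'}\longrightarrow N^k,\qquad u\otimes\lambda\longmapsto(u\otimes\lambda e_i)_i.
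\]
Let $\ell$ be a smooth Hecke eigenvector in $\widehat H^1$, viewed as a linear form on $P_D$, with eigensystem $\fy$. By the classical Jacquet--Langlands correspondence, $(P/\fy P)[1/p]$ is infinite dimensional. So some $e_i$ is not $\Lambda(T')$-torsion in it, and $\ell\otimes1$ vanishes on the kernel of our map. Such forms $\ell$ separate the points of the free $\Lambda(H_n)$-module $P_D$. The map is therefore injective, and $P_D$ is finite over $\T\br T$.

Next we show $\dim\T\leq3$. Take a saturated chain $\fa_0\subset\dots\subset\fa_l$ from a minimal prime to an irreducible point. Put $P_{-1}=P$, and let $P_i$ be the quotient of $P_{i-1}/\fa_iP_{i-1}$ by its $\T/\fa_i$-torsion. Each $P_i$ is non-zero, as one sees on the corresponding finite $\T$-modules. For $i\geq1$, it is a quotient of the cokernel of an injective endomorphism of $P_{i-1}$, so it has smaller canonical dimension over $\Lambda(H_n')$. As $P$ has dimension $4$ and $P_l$ has dimension at least $2$, we get $l\leq2$.

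So there is a finite map $R_0\to\T$. The fibres of $P$ and $P_D$ at the closed point of $R_0$ are finite over $\F\br{T'}$ and $\F\br T$, so they have dimension at most one. The modules $P$ and $P_D$ are finite free over Iwasawa algebras of three-dimensional groups. Flatness now follows from the miracle flatness criterion \cite[Prop.~A.30]{GN}.
\end{proof}

\begin{corollary}\label{cor:exact}
If $M\in\fC$ has finite length, then $\vS^0(M)$ and $\vS^2(M)$ are finite. Now let $\Pi$ be a Banach representation of finite length in the block, and $M\subset\Pi^*$ a lattice.
\begin{itemize}
\item[(i)] The modules $\vS^0(M)$ and $\vS^2(M)$ are finitely generated over $\cO$. The $\cO$-torsion of $\vS^1(M)$ is finite, and $\vS^1(M)/\varpi^k$ embeds in $\vS^1(M/\varpi^k)$ with finite cokernel.
\item[(ii)] We have $\vS^1(\Pi)\in\cC$. Its rank is the sum of the ranks of $\vS^1(\pi^\vee)$ over $\F\br T$, where $\pi$ runs through the constituents of the reduction of $\Pi$.
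\end{itemize}
\end{corollary}

\begin{proof}
For reducible $\bar\rho$, the first claim follows from Theorem \ref{thm:S}(i), (ii) by d\'evissage. In general, $\varpi,u_1,u_2$ is a regular sequence on $P$ and on $P_D$, so (G1) gives $\vS^2(P/(\varpi,u_1,u_2))=0$. The functor $\vS^2$ is left exact, so for irreducible $\bar\rho$ it kills the only irreducible object.

Part (i) follows from the long exact sequences for $\varpi^k:M\to M$. For (ii), take an irreducible point $\fy$. By Lemma \ref{lem:sen} and Corollary \ref{cor:support}, $(P_D/\fy P_D)[1/p]$ is dual to an object of $\cC$. On objects of finite length, $\vS^1$ is exact up to finite modules. Using \eqref{eq:fibre} and (i), we conclude that $\gr\vS^1(\pi^\vee)$ is supported on $\cY_n$ for every irreducible $\pi$ in the block and every $n$. Another application of (i) gives (ii).
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{thm:upper}
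For every absolutely irreducible $\rho$ we have $0<\rk\vS^1(\Pi(\rho))\leq2d$.
\end{theorem}

\begin{proof}
Fix $n\geq2$. Put $r=\rk\vS^1(\Pi(\rho))$ and $r'=\rk_{T'}\Pi(\rho)^*>0$. Both depend only on the block. We first prove
\begin{equation}\label{eq:ratio}
r=\frac{p+1}q\,r'.
\end{equation}
Let $\fa$ be a minimal prime of $\T$. By Lemma \ref{lem:types} and generic freeness, there is an irreducible point $\fy\supset\fa$ such that $P_D/\fa P_D$ is free over $(\T/\fa)\br T$ at the prime $\fy\br T$, and similarly for $P/\fa P$. Suppose that $(P/\fy P)[1/p]$ has $k\geq1$ constituents. By \eqref{eq:fibre} and Corollary \ref{cor:exact}, the generic ranks of these two modules are $kr$ and $kr'$.

Let $\mathcal Q$ be the skew field of fractions of $\Lambda(T\times H_n')$. A non-zero-divisor of $\T\br T$ divides a non-zero element of $R_0\br T$. By Proposition \ref{prop:flat} it acts injectively on $P\br T$, hence bijectively on the finite dimensional space $\mathcal Q\otimes P\br T$. This space is thus a module over the total ring of fractions of $\T\br T$, which is a product of fields indexed by the minimal primes. Its $\fa$-component has $\mathcal Q$-dimension $h'_\fa=\rk_{H_n'}(P/\fa P)$. Up to $\cO$-torsion we have $N=P_D\otimes_{\T\br T}P\br T$, so
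\[
\rk_{T\times H_n'}(N/\fa N)=kr\,h'_\fa,\qquad\sum_\fa h'_\fa=\rk_{H_n'}P.
\]
Symmetrically, with $h_\fa=\rk_{H_n}(P_D/\fa P_D)$,
\[
\rk_{H_n\times T'}(N/\fa N)=kr'h_\fa,\qquad\sum_\fa h_\fa=\rk_{H_n}P_D.
\]
Corollary \ref{cor:two}, applied to the $\cO$-flat quotient of $N/\fa N$, gives $2rh'_\fa=(p+1)r'h_\fa$. Summing over $\fa$ and using Lemma \ref{lem:types}, we obtain \eqref{eq:ratio}.

It remains to show $r'\leq4p^n$, since $4(p+1)p^n/q=2d$. Let $\pi$ be the reduction of $\Pi(\rho)$, and $W\subset\pi$ a sufficiently large finite dimensional $\GL_2(\Z_p)$-stable generating subspace. Let $\pi^+$ be the span of the $\smatr ab01W$ with $a,b\in\Z_p$ and $a\neq0$. This is the sum of the translates of $W$ over one half of the tree. So $\pi^+$ is stable under the Iwahori subgroup, and $\pi=\pi^++j\pi^+$.

By the construction of Colmez's functor \cite[\S IV]{Col}, $Y=(\pi^+)^\vee$ is finite of rank $2$ over $\F\br{\smatr1{\Z_p}01}$. It therefore has rank $2p^n$ over $\F\br{\gamma_2'-1}$. Give $Y$ a good filtration with $\mathrm{Fil}^0Y=Y$. Since $\gr Y$ is finite over $\F[y'+z']$, and both $y'+z'$ and $y'$ have degree $2q$, we have, as $l\to\infty$,
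\[
l\cdot\mathrm{rank}_{\F\br{T'}}Y+O(1)=\dim Y/\mathrm{Fil}^{2ql}Y\leq\dim Y/(\gamma_2'-1)^lY=2p^nl+O(1).
\]
The same argument applies to $j\pi^+$, using $\gamma_3'=j\gamma_2'j^{-1}$. Hence $r'\leq4p^n$.
\end{proof}

\subsection{Finite dimensional quotients}
Theorem \ref{thm:S}(iii) is a statement modulo $p$. To apply it to blocks that contain characters, we replace a lattice by a suitable complex.

\begin{proposition}\label{prop:noquot}
If $\rho$ is absolutely irreducible, then $\vS^1(\Pi(\rho))$ has no non-zero finite dimensional quotient, and $\vS^0(\Pi(\rho))=\vS^2(\Pi(\rho))=0$.
\end{proposition}

\begin{proof}
Write $\Pi=\Pi(\rho)$. The vanishing of $\vS^0(\Pi)$ follows from Theorem \ref{thm:S}(i). In this proof, $\Lambda$ is the Iwasawa algebra of a uniform open subgroup of $G$ or of $D^\times$, so of a group of dimension $4$, and $\EE^i=\Ext^i_\Lambda(-,\Lambda)$. These functors and the biduality maps respect the actions of the full groups, as in \cite[\S3]{Koh}.

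The module $\Pi^*$ has dimension one, and it is pure by irreducibility. So it is Cohen--Macaulay, and $\Pi^*=\EE^3(Y)$ for the Cohen--Macaulay module $Y=\EE^3(\Pi^*)$. Suppose that $Y$ has a character $\chi$ as a quotient, with kernel $Y'$. We get an exact sequence
\[
0\to\Pi^*\to\EE^3(Y')\to\EE^4(\chi)\to0.
\]
It does not split, since $\EE^3(Y')$ is pure. This contradicts Theorem \ref{thm:PT}(iv). Hence a lattice in $Y$ has finite $\SL_2(\Q_p)$-coinvariants. Let $M'$ be the kernel of the map to these coinvariants. As $\SL_2(\Q_p)$ is perfect, $M'$ has no coinvariants. So $\pi'=(M'/\varpi)^\vee$ satisfies $\cS^0(\pi')=0$.

Let $\mathcal K_k$ be the complex of smooth vectors in the complex of continuous functions $G^{\bullet+1}\to\varpi^{-k}M'/M'$, and put $\mathcal K=\varinjlim_k\mathcal K_k$. The construction is exact in the coefficients, and $\mathcal K_1$ represents $\DD\pi'$. So there is an exact sequence
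\[
0\to\DD\pi'\to\mathcal K\xrightarrow{\varpi}\mathcal K\to0.
\]
By Poincar\'e duality for uniform open subgroups $U\subset G$,
\[
H^i(\mathcal K)=\varinjlim_{U,k}H^i(U,\varpi^{-k}M'/M')=\mathrm{Tor}^\Lambda_{4-i}(\Lambda^\vee,M')=\EE^{4-i}(M')^\vee.
\]
Thus $H^i(\mathcal K)^\vee[1/p]$ is $\Pi^*$ for $i=1$, and zero otherwise.

We now pass to $D^\times$ and put $L=R\cS(\mathcal K)^\vee$. This is a perfect complex of $\Lambda$-modules. After inverting $p$, its cohomology is $\vS^1(\Pi)^*$ in degree $-2$ and $\vS^2(\Pi)^*$ in degree $-3$. Pontryagin duality transforms $\DD$ into $R\Hom_{\Lambda/\varpi}(-,\Lambda/\varpi)[4]$. Theorem \ref{thm:S}(iii) therefore gives
\[
R\Hom_\Lambda(L,\Lambda)\otimes^{\mathbf L}_\cO\F\cong R\cS(\pi')^\vee[-6].
\]
Since $\cS^0(\pi')=0$, the right side lies in degrees at most $5$. By Nakayama's lemma, so does $R\Hom_\Lambda(L,\Lambda)$.

The space $\vS^2(\Pi)^*$ is finite dimensional by Corollary \ref{cor:exact}, so only $\EE^4$ can be non-zero on it. Hence the cohomology of $R\Hom_\Lambda(L,\Lambda)[1/p]$ in degrees $6$ and $7$ is $\EE^4(\vS^1(\Pi)^*)$ and $\EE^4(\vS^2(\Pi)^*)$, and both must vanish. Over $\Lambda[1/p]$, the functor $\EE^4$ turns injections into surjections and preserves the dimension of finite dimensional modules. The proposition follows.
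\end{proof}

\section{The main result}\label{sec:main}

\subsection{The Galois action}
Keep the setting of \S\ref{ss:global}. For large $k$, let $\cU_k$ be obtained from $\cU$ by replacing its component at $\fq$ with $1+p^kM_2(\Z_p)$. Let $\Sigma$ be the set of irreducible points of $R$ that come from some $\T(\cU_k)$.

\begin{proposition}\label{prop:dense}
The set $\Sigma$ is dense in $\Spec R$.
\end{proposition}

\begin{proof}
Let $Z_k$ be the image of $\Spec\T(\cU_k)$. It is closed and equidimensional of dimension $3$, and $\Sigma\cap Z_k$ is dense in it. Suppose that $\Sigma$ is not dense. Its closure then has dimension $3$, so the increasing sequence $Z_k$ is equal to a fixed $Z$ for $k\geq k_0$.

Let $\chi=(\alpha_1,\alpha_2)$ be a pair of distinct finite order characters of $\Z_p^\times$ with product $\zeta|_{\Z_p^\times}$. It defines a character of the subgroup of $\GL_2(\Z_p)$ that is upper triangular modulo the conductor of $\alpha_1/\alpha_2$. The irreducible smooth representations containing this character are the principal series induced from extensions of $\chi$, and they contain it once. We say that they have type $\chi$. By projectivity of $P(\cU_{k_0})$, every $\chi$ lifting an Iwahori eigencharacter of $S_\psi(\cU_{k_0},\F)_\fm$ occurs at level $\cU_{k_0}$. So infinitely many types occur.

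A reducible point attached to a form of type $\chi$ is a sum of two characters whose restrictions to inertia have finitely many possibilities, determined by $\chi$. Such points lie on finitely many curves of unramified twists, and each curve belongs to finitely many types. The reducible locus of $Z[1/p]$ has dimension at most one. So we can fix a type $\chi$ that occurs, and none of whose curves is contained in $Z$.

Then only finitely many representations of type $\chi$ occur in all the spaces $S_\psi(\cU_k,\cO)_\fm\otimes\overline E$ together. Indeed, those attached to reducible points are determined by finitely many points of $Z$, by (G2). One attached to an irreducible point $\fx$ embeds in $\Pi(\rho_\fx)$ by Theorem \ref{thm:PT}(iv). As $\fx\in Z_{k_0}$, it then occurs already at level $\cU_{k_0}$.

The tower at $\fq$ is free and pro-$p$. So the $\chi$-eigenspace at level $\cU_k$ has $p^{3(k-k_0)}$ times the dimension that it has at level $\cU_{k_0}$. On the other hand, the multiplicity $m_k$ of a fixed principal series is $o(p^{3k})$, by the argument of DeGeorge and Wallach \cite{DW}. To recall it, let $\varphi$ be the matrix coefficient of a unit vector, with complex coefficients, and let $\Omega\subset G/\Q_p^\times$ be compact. For large $k$, the set $\Omega$ injects under every orbit map into the adelic quotient of level $\cU_k$ modulo the centre. Computing the Hilbert--Schmidt norm of $\overline\varphi\cdot1_\Omega$ shows that $m_k\int_\Omega|\varphi|^2$ is at most the volume of this quotient, which is a constant times $p^{3k}$. A principal series is not square integrable, so the integral can be made arbitrarily large. This is a contradiction.
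\end{proof}

\begin{proposition}\label{prop:isotypic}
For every absolutely irreducible $\rho$, the representation $\vS^1(\Pi(\rho))$ is $\rho(-1)$-isotypic.
\end{proposition}

\begin{proof}
Let $t:G_{\Q_p}\to R$ be the universal trace. For $g\in G_{\Q_p}$, the operator
\[
\Delta_g=g^2-t(g)g+\zeta\varepsilon(g)
\]
acts on $\cS^1(\pi)(1)$, naturally for $\pi$ in the block. By duality it is an endomorphism of the functor $\vS^1$ on $\fC$. On objects of finite length, define
\[
\mathcal F(M)=\vS^1(M)[(\gamma_1-1)^{-1}].
\]
By Corollary \ref{cor:exact}, $\mathcal F$ is exact. It kills characters, so it factors through the quotient category of Theorem \ref{thm:PT}(ii).

Let $M''$ be a lattice in a finite sum of representations $\Pi(\rho_\fx)^*$ with $\fx\in\Sigma$. By (G2), (G3) and \eqref{eq:fibre}, the image of $\Delta_g$ on $\vS^1(M'')$ is finitely generated over $\cO$. By Corollary \ref{cor:exact}(i), $\Delta_g$ kills $\mathcal F(M''/\varpi^l)$ for all $l$.

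Now let $M\subset\Pi(\rho)^*$ be a lattice, and let $I_\fx\subset\cO\br{G_{\Q_p}}$ be the annihilator of $\rho_\fx$. By Proposition \ref{prop:dense}, $\tr\rho$ vanishes on the ideal $\bigcap_{\fx\in\Sigma}I_\fx$. As $\rho$ is absolutely irreducible, this ideal kills $\rho$. By compactness, for each $k$ a finite intersection of the $I_\fx$ kills $\vV(M/\varpi^k)$. So $\vV(M/\varpi^k)$ is a subquotient of some $\vV(M''/\varpi^l)$. By Theorem \ref{thm:PT}(ii), $M/\varpi^k$ is a subquotient of $M''/\varpi^l$ in the quotient category. Hence $\Delta_g$ kills
\[
\mathcal F(M/\varpi^k)=(\vS^1(M)/\varpi^k)[(\gamma_1-1)^{-1}]
\]
for every $k$. By Krull's intersection theorem, it kills the localization of the finite $\Lambda(T)$-module $\vS^1(M)$ at the prime $(\varpi)$. But $\vS^1(M)[1/p]$ is torsion-free, by Proposition \ref{prop:noquot} and Lemma \ref{lem:free}. So $\Delta_g=0$ on $\vS^1(\Pi(\rho))$.

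Finally, the quotient of $E[G_{\Q_p}]$ by the Cayley--Hamilton relations of $\rho$ is $\End_E(\rho)$, by Boston, Lenstra and Ribet \cite{BLR}. The proposition follows.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:isotypic}, $\vS^1(\Pi(\rho))\cong\rho(-1)\otimes\JL(\rho)$. By Corollary \ref{cor:exact} and Theorem \ref{thm:upper}, $\JL(\rho)$ lies in $\cC$ and $0<\rk\JL(\rho)\leq d$. Its rank is divisible by $d$, so it equals $d$. The subspace $\JL(\rho)^{\lalg}$ is finite dimensional by Proposition \ref{prop:lalg}. Hence $J(\rho)$ has rank $d$ and no non-zero finite dimensional subrepresentation. It has no such quotient either, by Proposition \ref{prop:noquot}. Now apply Theorem \ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
After enlarging $E$ we may assume that $\Pi$ lies in one block and has absolutely irreducible constituents. By Corollary \ref{cor:exact}, $\vS^1$ takes values in $\cC$ and is exact up to finite dimensional representations. So we may assume that $\Pi$ is irreducible. Characters give finite dimensional representations, and the case $\Pi=\Pi(\rho)$ has just been treated.

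In the remaining case $\dim\vV(\Pi)=1$, and the reduction of $\Pi$ is $\pi_1$ or $\pi_2$ up to characters. By Theorem \ref{thm:criterion}, it suffices to show that the rank $r_i$ of $\vS^1(\pi_i^\vee)$ equals $d$. Each $\pi_i$ lifts to a unitary principal series with central character $\zeta$, so $d$ divides $r_i$. Applying Theorem \ref{thm:main} to an irreducible point of the block gives $r_1+r_2=2d$. By \cite[Prop.~5.4]{Koh}, $\DD\pi_1$ is a twist of $\pi_2[-1]$. So Theorem \ref{thm:S}(iii) shows that $R\cS(\pi_1)$ has finite cohomology if and only if $R\cS(\pi_2)$ does. Thus neither $r_i$ is zero, and $r_1=r_2=d$.
\end{proof}

\subsection{Self-twists at classical points}

\begin{proposition}\label{prop:twists}
In the setting of \S\ref{ss:global}, let $\fy$ be an irreducible point whose eigenspace in $\widehat H^1$ contains an absolutely irreducible locally algebraic representation $\tau$ of $D^\times$. Then $X(V)\subset X(\tau)$ for $V=J(\rho_\fy)$ and $V=J(\rho_\fy)^{\an}$. In particular, if $\rho_\fy$ is semistable and not crystalline, then $V$ is absolutely irreducible under every open subgroup of $D^\times$.
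\end{proposition}

\begin{proof}
Let $\sigma$ be an absolutely irreducible finite dimensional representation with central character $\zeta$. Write $H_i(\sigma,Y)=H_i(D^\times/\Q_p^\times,\sigma\otimes Y)$ for continuous homology. The distribution algebra is flat over the Iwasawa algebra \cite{ST}, so these groups are the same for the duals of $J(\rho_\fy)$ and $J(\rho_\fy)^{\an}$. It suffices to show that $H_*(\sigma,J(\rho_\fy)^*)\neq0$ exactly when $\sigma\cong\tau$.

We may assume $\fy\cap R_0=(u_1,u_2)$. Let $Y$ be the $\fy$-primary summand of $(P_D/(u_1,u_2))[1/p]$. By Theorem \ref{thm:PT}(iv) and Proposition \ref{prop:noquot}, it is a successive extension of copies of $\JL(\rho_\fy)^*$. By flatness, $H_*(\sigma,Y)$ is the Koszul homology of $u_1,u_2$ on the finite dimensional space $H_0(\sigma,P_D[1/p])_\fy$. By strong multiplicity one, this space is non-zero exactly when $\sigma\cong\tau$. Looking at the lowest non-zero degree, we get $H_*(\sigma,\JL(\rho_\fy)^*)=0$ for $\sigma\not\cong\tau$, and $\JL(\rho_\fy)^{\lalg}$ is a non-zero multiple of $\tau$.

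By comparison with Lie algebra homology, $H_*(\sigma,\tau^*)=0$ for $\sigma\not\cong\tau$, while $H_3(\tau,\tau^*)\neq0$. By Poincar\'e duality and Proposition \ref{prop:noquot}, $H_3(\tau,\JL(\rho_\fy)^*)=0$. The long exact sequence now gives $H_2(\tau,J(\rho_\fy)^*)\neq0$, and the vanishing for all other $\sigma$.

In the semistable non-crystalline case, $\tau$ is a twist of an algebraic representation by a character. It is then irreducible under $D^1$, so $X(\tau)$ is trivial.
\end{proof}

Such semistable points exist in every block with $\zeta=1$. Indeed, for $k\geq p$ the reduction of $\Sym^{2k}\otimes\det^{-k}$ has every irreducible mod $p$ representation of $\cO_D^\times/\Z_p^\times$ as a constituent. By (G1), an unramified twist of it occurs in $\widehat H^1$. The corresponding $\rho_\fy$ is semistable and not crystalline, with weights differing by $2k+1>1$, so it is irreducible.

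\section{Appendix: weighted filtrations}

The results below are versions of those in \cite[\S4]{ST} and \cite{Sor}. Our weights need not come from a $p$-valuation, so we give the proofs.

Let $H$ be a uniform group with ordered basis $\gamma_1,\dots,\gamma_r$. Put $b_i=\gamma_i-1$, and fix positive integers $w_i$. Using expansions in ordered monomials, define $w$ on $\F\br H$, and $v_s$ on $\Lambda(H)[1/p]$ for rational $s>0$, by
\[
w\Big(\sum a_\alpha b^\alpha\Big)=\min_{a_\alpha\neq0}\sum_iw_i\alpha_i,\qquad v_s\Big(\sum a_\alpha b^\alpha\Big)=\min_\alpha\Big(v(a_\alpha)+s\sum_iw_i\alpha_i\Big).
\]
If $a\in\Lambda(H)$ has reduction $\bar a$, then $v_s(a)\geq\min(v(\varpi),s\,w(\bar a))$. If moreover $s\,w(\bar a)<v(\varpi)$, then equality holds, and $a$ and $\bar a$ have the same leading terms. We assume
\begin{equation}\label{eq:comm}
w(\gamma_i\gamma_k\gamma_i^{-1}\gamma_k^{-1}-1)>w_i+w_k\qquad\text{for all }i\neq k.
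\end{equation}
Let $\cD_s=\cD_s(H)$ be the completion of $\Lambda(H)[1/p]$ for $v_s$. The ordered expansions show that $\cD(H)=\varprojlim_{s\to0}\cD_s$.

\begin{lemma}
The function $w$ is a valuation, with graded ring $\F[x_1,\dots,x_r]$, where $x_i$ is the symbol of $b_i$. For small $s$, the function $v_s$ is a valuation and $\gr\cD_s=(\gr E)[x_1,\dots,x_r]$.
\end{lemma}

\begin{proof}
Let $\mathrm{Fil}^\lambda\subset\Lambda(H)$ be the closed span of the words $ab_{i_1}\cdots b_{i_l}$, in any order, with $a\in\cO$ and $v(a)+s(w_{i_1}+\dots+w_{i_l})\geq\lambda$. This is a ring filtration with discrete jumps. It defines the topology, and $\mathrm{Fil}^\lambda$ contains $\{v_s\geq\lambda\}$. For small $s$, condition \eqref{eq:comm} gives
\[
b_ib_k-b_kb_i=(\gamma_i\gamma_k\gamma_i^{-1}\gamma_k^{-1}-1)\gamma_k\gamma_i\in\mathrm{Fil}^{>s(w_i+w_k)}.
\]
So every word agrees with the corresponding ordered monomial up to terms of higher filtration. Successive approximation gives $\mathrm{Fil}^\lambda=\{v_s\geq\lambda\}$, and the claims follow. The proof for $w$ is the same.
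\end{proof}

These filtered rings are complete, with commutative noetherian graded rings. Hence the support of the graded module of a finite module, and its generic multiplicities, are independent of the good filtration and additive in exact sequences \cite{LvO}. In particular a finite module and its graded module have the same rank. We also use that a compact $\Lambda(H)$-module $M$ is finitely generated if $\gr\overline M$ is, and that $M$ and $\overline M$ then have the same rank if $M$ is $\cO$-flat.

\begin{lemma}\label{lem:compare}
Let $M$ be a finitely generated $\cO$-flat $\Lambda(H)$-module, and put $M_s=\cD_s\otimes_{\Lambda(H)}M$. Filter $\overline M$ and $M_s$ using a fixed set of generators of $M$. Then $\gr M_s=\gr E\otimes_\F\gr\overline M$ for all small $s$.
\end{lemma}

\begin{proof}
Choose finite filtered free modules and a sequence $\overline F_2\to\overline F_1\to\overline F_0\to\overline M\to0$ which is exact on graded modules. Since $M$ is $\cO$-flat, it lifts to an exact sequence $F_2\to F_1\to F_0\to M\to0$. The two matrices have finitely many entries. So for small $s$, the complex $\cD_s\otimes F_\bullet$ is filtered, with graded complex $\gr E\otimes\gr\overline F_\bullet$. This is exact in degree one. By completeness, the map $\cD_s\otimes F_1\to\cD_s\otimes F_0$ is strict, and the claim follows on taking cokernels.
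\end{proof}

\end{document}
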